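\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb}
\usepackage{algorithmic}
\usepackage{float}
\usepackage[margin=1in]{geometry}

\floatstyle{ruled}
\newfloat{algo}{tbp}{lop}
\floatname{algo}{Algorithm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\Proof}{\smallskip\noindent\textit{\textbf{Proof}}\quad}
\newcommand{\Proofof}[1]{\smallskip\noindent\textit{\textbf{Proof of #1:}}\quad}
\newcommand{\QED}{\hfill\ensuremath{\blacksquare}\medskip}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\Ex}{\mathbf{E}}

\begin{document}

\title{Solving Directed Laplacian Systems in Logarithmic Time\\ Using Random Splicing}
\author{Claude}
\date{Autonomous unpublished manuscript}
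\maketitle

\begin{abstract}
We give a parallel algorithm for linear systems in Laplacians of Eulerian
directed graphs, and more generally in row-column diagonally dominant
matrices. For a graph with $n$ vertices, $m$ arcs and polynomially bounded
weights, it builds and applies a preconditioner in $O(\log n)$ time and
$m\log^{O(1)}n$ work on an EREW PRAM. With $O(mn^{\delta})$ work, for any
fixed $\delta>0$, it reaches error $1/\mathrm{poly}(n)$ in $O(\log n)$
total time. These time bounds are optimal for any number of processors.
The algorithm squares the graph repeatedly by joining the arcs that enter
each vertex to the arcs that leave it in a random order. It calls no
decomposition or sparsification routine, and each squaring takes constant
time.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Laplacian linear systems connect many graph problems to numerical linear
algebra, and a fast parallel solver for them leads to work-efficient
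parallel algorithms that are hard to obtain by other means. This was the
main motivation for the low diameter decomposition of Miller, Peng and
Xu~\cite{MPX13}, which sped up the solver of Blelloch et al.~\cite{BGKMPT11}.
The question behind these papers is how little parallel time a solver
needs when its work is close to linear.

For undirected graphs, the solver of~\cite{BGKMPT11} has depth roughly
$m^{1/3}$. Peng and Spielman~\cite{PS14} reduced the depth to
polylogarithmic, and Sachdeva and Zhao~\cite{SZ23} obtained
$O(\log^2 n\log\log n\,\log(1/\epsilon))$ for error $\epsilon$.

Directed Laplacians govern PageRank, hitting times and stationary
distributions of Markov chains that are not reversible. Cohen et
al.~\cite{CKPPSV16} reduced these problems to the Eulerian case, which
can be solved sequentially in nearly linear time~\cite{CKKPPRS18,PSo22}.
Eulerian systems include the undirected ones and are harder in two ways.
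Any sampling of the graph has to keep every vertex exactly balanced, and
there is no single energy norm in which the errors of successive
approximations add up. In this paper we determine the parallel time
needed to solve them.

\begin{definition}
\label{def:solution}
The Laplacian of a weighted directed graph is
$L=\sum_{u\to v}w_{uv}\,e_u(e_u-e_v)^T$. The graph is Eulerian if at each
vertex the total weight entering equals the total weight leaving. In that
case $S=(L+L^T)/2$ is an undirected Laplacian. For $b$ in the range of
$L$, a vector $x$ is an $\epsilon$-solution of $Lx=b$ if
\[
\|x-L^+b\|_S\le\epsilon\,\|b\|_{S^+}.
\]
\end{definition}

Here $\|x\|_A=(x^TAx)^{1/2}$, and $A^+$ is the pseudoinverse. For
undirected graphs $\|b\|_{S^+}=\|L^+b\|_S$, so this is the usual relative
error. For directed graphs with weights in $[1,U]$ we have
$\|L^+b\|_S\le\|b\|_{S^+}\le4n^3U\|L^+b\|_S$ by Fact~\ref{fact:basic}.
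The choice between the two norms therefore disappears at inverse
polynomial accuracy.

Our model is the EREW PRAM with unit cost arithmetic and random words.
Input graphs have no loops, parallel arcs or isolated vertices.

\begin{theorem}
\label{thm:main}
Consider an Eulerian graph with $n$ vertices, $m$ arcs and weights in
$[1,U]$. Let $0<\epsilon\le\gamma\le1/2$, and put $N=nU/\epsilon$ and
$r=\lceil\log(1/\epsilon)/\log(1/\gamma)\rceil$. For any constant $d$,
there is an algorithm \textsc{Solve} that returns an $\epsilon$-solution
of $Lx=b$ with probability at least $1-N^{-d}$, using $O(r\log N)$ time and
$r\,m\,\gamma^{-4}\log^{O(1)}N$ work.
\end{theorem}

For $U\le\mathrm{poly}(n)$ and a fixed $\delta>0$, three choices of
$\gamma$ give the following bounds.
\begin{center}
\begin{tabular}{llll}
\hline
error $\epsilon$ & $\gamma$ & time & work\\
\hline
$1/\mathrm{polylog}(n)$ & $\epsilon$ & $O(\log n)$ & $m\log^{O(1)}n$\\
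$1/\mathrm{poly}(n)$ & $n^{-\delta/5}$ & $O(\log n)$ & $O(mn^{\delta})$\\
$1/\mathrm{poly}(n)$ & $1/\log n$ & $O(\log^2n/\log\log n)$ & $m\log^{O(1)}n$\\
\hline
\end{tabular}
\end{center}
All preprocessing is included. The time in the first two rows is, up to a
constant, the time needed to add $n$ numbers. It cannot be improved, even
with concurrent reads and unlimited processors (Lemma~\ref{lem:lower}).

The theorem extends to matrices that are diagonally dominant in both rows
and columns (Corollary~\ref{cor:rcdd}). For arbitrary directed graphs with
polynomially bounded weights, it gives PageRank with any inverse polynomial
restart probability in $O(\log^2n)$ time and $O(mn^\delta)$ work
(Corollary~\ref{cor:markov}).

Section~\ref{sec:related} describes the algorithm and its sources, and
Section~\ref{sec:notations} collects the facts we use. The preconditioner
is analyzed in Section~\ref{sec:analysis} and implemented in
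Section~\ref{sec:implementation}. Section~\ref{sec:conclusion} lists what
remains open. The extensions and the lower bound are in
Appendix~\ref{sec:extensions}.

\section{Overview and Related Works}
\label{sec:related}

Let $L$ be a Laplacian, $\theta$ a step size, and $P=I-\theta L$. On the
range of $L$, provided $P$ is invertible,
\begin{equation}
\label{eq:identity}
L^{-1}=\theta I+P\,(L-\theta L^2)^{-1}P .
\end{equation}
The matrix $L-\theta L^2$ describes walks of two steps, and it admits a
step size about twice as large. Using a sparse approximation of it and
recursing gives a chain of $O(\log n)$ levels. This is the framework of
Peng and Spielman~\cite{PS14}. To finish in $O(\log n)$ time we can spend
only constant time per level, both in building the chain and in applying
it. That is too little to sparsify a graph, or even to add up the values
at the neighbors of one vertex. Algorithm~\ref{alg:solve} outlines what we
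do instead.

\begin{algo}[ht]
\textsc{Solve}

\underline{Input:} Eulerian graph with Laplacian $L$, vector $b$,
parameters $\epsilon$ and $\gamma$.

\underline{Output:} An $\epsilon$-solution of $Lx=b$, with high probability.

\begin{algorithmic}[1]
\STATE Replace each vertex by a path, making all in-degrees and out-degrees
at most $3$.
\STATE For all vertices and all levels at once, draw independent random
permutations.
\STATE Obtain each level from the previous one by joining incoming arcs to
outgoing arcs according to these permutations.
\STATE Let $\widetilde Z$ evaluate the recursion~\eqref{eq:identity}, with
all levels running simultaneously and averaging along a constant degree
expander inside each vertex.
\STATE Starting at $x=0$, repeat $x\gets x+\widetilde Z(b-Lx)$ for $O(r)$
rounds.
\end{algorithmic}
\caption{Outline of the Solver}
\label{alg:solve}
\end{algo}

We call Step 3 \emph{splicing}. It acts on arcs that all have the same
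small weight. It amounts to composing permutations, so it takes constant
time and keeps the graph exactly Eulerian. Its error is small as long as
each arc has small leverage, meaning weight times effective resistance. A
new arc spans two old ones and has half their weight, so leverage hardly
grows and never has to be estimated. Weight that is too light to matter at
the current level is left in place until a later level.

The main difficulty is to show that errors do not compound along a
directed chain. The squaring solver of Cohen et al.~\cite{CKPPRSV17} allows
for a loss exponential in the number of levels. It therefore uses short
chains inside a recursion, which costs a factor $n^{o(1)}$. Ahmadinejad et
al.~\cite{AKMPSV20,APPSV23} introduced stronger notions of approximation
that behave well under powering. We keep the notion of~\cite{CKPPRSV17}
and use a second identity,
\begin{equation}
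\label{eq:additive}
(L-\theta L^2)^{-1}=L^{-1}+\theta P^{-1}.
\end{equation}
If the walk is slightly lazy, the last term is under control, and the
inverse changes only additively from level to level. This lets us show
that the loss over the whole chain is polynomial in its length.

Finally, the degrees in the chain are at least polylogarithmic, so exact
sums at each level would be too slow. In Step 4 each level starts from
rough values and passes on corrections as they arrive. The error may grow
by a constant factor per level, but it halves at each time step.

Several other ingredients come from earlier work. Splitting edges into
light copies and bounding leverage by the triangle inequality for
resistances is due to Kyng and Sachdeva~\cite{KS16}. Squaring by placing a
sparse graph between the incoming and outgoing arcs of each vertex is the
idea of Rozenman and Vadhan~\cite{RV05}. They use an expander, which
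multiplies the degree, where we use a single matching. Cohen et
al.~\cite{CKKPPRS18} combined degree-preserving sampling with matrix
martingales, and measured error in a norm assembled from all stages of an
elimination. We do the same for the stages of squaring. The update rule in
Step 4 is known in control theory as dynamic average
consensus~\cite{ZM10}. Cheng and Wang~\cite{CW24} also interleave several
precisions, to approximate powers of stochastic matrices by circuits of
polynomial size, unbounded fan-in and logarithmic depth.

\section{Background and Notations}
\label{sec:notations}

We write $|x|$ for the Euclidean norm and $\|A\|$ for the operator norm.
For an Eulerian graph,
\[
S=\tfrac12\sum_{u\to v}w_{uv}(e_u-e_v)(e_u-e_v)^T .
\]
Loops contribute nothing to $L$ or $S$. Let $\HH$ be the space of vectors
that sum to zero on each connected component. Both $L$ and $L^T$ preserve
$\HH$ and vanish on $\HH^\perp$. In
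Sections~\ref{sec:notations}--\ref{sec:implementation}, inverses and
semidefinite inequalities are taken on $\HH$. The effective resistance
$(e_u-e_v)^TS^{-1}(e_u-e_v)$ is a metric on each component.

\begin{fact}
\label{fact:basic}
Let $L$ be an Eulerian Laplacian on $n$ vertices.
\begin{enumerate}
\item $\|S\|\le\|L\|$, and $\|L\|$ is at most twice the largest total
weight of non-loop arcs leaving a vertex.
\item If all weights are at least $1$, then $S\succeq I/(2n^2)$.
\item $L$ is invertible on $\HH$, and every $y\in\HH$ satisfies
$\|L^{-1}y\|_S^2=\|L^{-T}y\|_S^2=y^TL^{-1}y\le\|y\|_{S^{-1}}^2$.
\end{enumerate}
\end{fact}

The first part follows from the absolute row and column sums. For the
second, a unit vector summing to zero on a component has two entries that
differ by at least $n^{-1/2}$, and a path of fewer than $n$ edges joins
them. For the third, $x=L^{-1}y$ satisfies
$\|x\|_S^2=x^TLx=x^Ty\le\|x\|_S\|y\|_{S^{-1}}$, and likewise for $L^T$.

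We use the rectangular matrix Freedman inequality and one explicit
expander.

\begin{fact}[Tropp~\cite{Tro11}]
\label{fact:freedman}
Let $X_1,X_2,\ldots$ be a finite martingale difference sequence of
$n\times n$ matrices with $\|X_i\|\le R$, and let $\Ex_i$ denote
expectation given the past before step $i$. If
$\|\sum_i\Ex_iX_iX_i^T\|$ and $\|\sum_i\Ex_iX_i^TX_i\|$ are always at most
$\sigma^2$, then
\[
\mathbf{Pr}\Big[\big\|\textstyle\sum_iX_i\big\|\ge t\Big]
\le2n\exp\Big(-\dfrac{t^2/2}{\sigma^2+Rt/3}\Big).
\]
\end{fact}

\begin{fact}[Margulis, Gabber--Galil; see {\cite[Section 8]{HLW06}}]
\label{fact:expander}
For every $q$ there is a symmetric matrix that is the average of eight
explicit affine permutations of $\mathbb{Z}_q^2$ and has norm at most
$5\sqrt2/8$ on vectors that sum to zero. Its twelfth power has norm at most
$1/4$ on these vectors.
\end{fact}

Sorting $s$ keys takes $O(\log s)$ time and $O(s\log s)$ work on an EREW
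PRAM~\cite{Col88}, and the same bounds cover prefix sums and broadcasting.

\section{Analysis}
\label{sec:analysis}

In this section the graph is Eulerian, with $n$ vertices, weights in
$[1,W]$, and at most three arcs entering and three leaving each vertex.
Section~\ref{sec:implementation} removes the degree restriction. Fix
$\bar N\ge nW/\gamma$ and a sufficiently large constant $C$, and set
\[
\ell=\lceil C\log\bar N\rceil,\qquad
\eta=\frac{\gamma}{C\ell^9},\qquad
k=\lceil C\ell^2/\eta^2\rceil,\qquad
g=\lceil Ck/\eta^2\rceil .
\]
Here $\ell$ is the number of levels and $\eta$ is the error per level. For
$0\le j\le\ell$, the arc weight, degree and step size at level $j$ are
\[
\omega_j=W2^{-j},\qquad\Delta_j=(\ell+j)g,\qquad
\theta_j=\frac1{2\Delta_j\omega_j}.
\]
Thus $1.9\le\theta_{j+1}/\theta_j\le2$. The quantity $n^2/(\theta_0\eta^2)$
is bounded by a fixed polynomial in $C$, $\ell$ and $\bar N$, so for large
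$C$,
\begin{equation}
\label{eq:long}
1.1^{\ell}\,\theta_0\ge2n^2/\eta^2 .
\end{equation}

The graph $G_j$ at level $j$ has two kinds of arcs. The \emph{waiting} arcs
are the arcs of the input, each with a remaining weight in $[0,k\omega_j)$.
The \emph{active} arcs all have weight $\omega_j$ and may be loops or
parallel. Active arcs entering a vertex $z$ occupy its \emph{in-slots}
$1,\ldots,d_z^-$, and those leaving it occupy its \emph{out-slots}
$1,\ldots,d_z^+$. In $G_0$ each input arc waits with its full weight, and
each vertex has $\Delta_0$ active loops. Algorithm~\ref{alg:splice} produces
the other levels.

\begin{algo}[ht]
\textsc{Splice}

\underline{Input:} $G_j$, and for each vertex $z$ an independent uniform
permutation $\pi_z$ of $\{1,\ldots,\Delta_j\}$.

\underline{Output:} $G_{j+1}$.

\begin{algorithmic}[1]
\STATE Split each active arc $e$ into parallel copies $e'$ and $e''$ of
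weight $\omega_{j+1}$.
\STATE For each $z$ and $i\le\Delta_j$, let $e=(u\to z)$ occupy in-slot $i$
of $z$, and let $f=(z\to v)$ occupy out-slot $\pi_z(i)$. Replace $e'$ and
$f''$ by one arc $u\to v$ of weight $\omega_{j+1}$. Unused copies stay
active.
\STATE From each waiting arc of weight at least $k\omega_{j+1}$, subtract
$k\omega_{j+1}$ and create $k$ active copies of the arc.
\STATE Add active loops at each $z$ until $\min(d_z^-,d_z^+)=\Delta_{j+1}$.
\end{algorithmic}
\caption{Squaring by Random Splicing}
\label{alg:splice}
\end{algo}

Let $L_j$ be the Laplacian of $G_j$, so that $L_0=L$, and define
\[
S_j=\tfrac12(L_j+L_j^T),\qquad P_j=I-\theta_jL_j,\qquad
T_j=L_j-\theta_jL_j^2,\qquad E_j=L_{j+1}-T_j .
\]
We abbreviate $\|x\|_j=\|x\|_{S_j}$ and $\|y\|_j^*=\|y\|_{S_j^{-1}}$, and
write $R_j$ for effective resistance in $S_j$. The space $\HH$ is always
that of the input. We begin with properties that hold for every choice of
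the permutations.

\begin{lemma}
\label{lem:structure}
Each $G_j$ is well defined and Eulerian, and none of its arcs joins two
components of the input. All its slot counts lie in
$[\Delta_j,\Delta_j+3k]$, and $\|\theta_jL_j\|\le1-1/(4\ell)$. In
particular $\|P_j^{-1}\|\le4\ell$.
\end{lemma}

\Proof
We use induction on $j$. Each replacement in Step 2 lowers the weights
entering and leaving $z$ by the same amount, and changes no other total.
The other steps also preserve balance, and no step joins two components.
A waiting weight below $k\omega_j=2k\omega_{j+1}$ is below $k\omega_{j+1}$
after Step 3.

Step 2 turns a slot count $d\le\Delta_j+3k$ into $2d-\Delta_j$, and Step 3
adds at most $3k$. All counts are then at most
$\Delta_j+9k\le\Delta_{j+1}$, so Step 4 is possible. The waiting weight
entering or leaving a vertex is at most $3k\omega_{j+1}$. Balance therefore
gives $|d_z^--d_z^+|\le3k$.

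The non-loop weight leaving a vertex of $G_{j+1}$ is at most
$(\Delta_j+12k)\omega_{j+1}\le(\Delta_{j+1}-g/2)\omega_{j+1}$. In $G_0$ it
is at most $3W\le(\Delta_0-g/2)\omega_0$. By Fact~\ref{fact:basic},
$\|\theta_jL_j\|\le1-g/(2\Delta_j)\le1-1/(4\ell)$ at every level.
\QED

Next we show that one splice is close to one squaring, provided that the
active arcs have small leverage.

\begin{lemma}
\label{lem:onelevel}
Fix $G_j$. Suppose that $S_j\succ0$ and that $\omega_jR_j(u,v)\le8/k$ for
every active arc $u\to v$. With probability at least $1-2ne^{-\ell}$, we
have $|x^TE_jy|\le\eta\|x\|_j\|y\|_j$ for all $x$ and $y$.
\end{lemma}

\Proof
We drop the subscript from $\omega$, $\Delta$ and $\theta$. If $u\to z$
occupies in-slot $i$ of $z$, put $p_{z,i}=e_z-e_u$. If $z\to v$ occupies
out-slot $i$, put $q_{z,i}=e_z-e_v$. Replacing unit arcs $u\to z\to v$ by
$u\to v$ changes a Laplacian by $-(e_z-e_u)(e_z-e_v)^T$. Steps 1, 3 and 4
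do not change it. Hence
\begin{equation}
\label{eq:step}
L_{j+1}=L_j-\frac\omega2\sum_z\sum_{i\le\Delta}p_{z,i}\,q_{z,\pi_z(i)}^T .
\end{equation}

\emph{The mean.} Put $p_z=\omega\sum_{i\le\Delta}p_{z,i}$ and
$q_z=\omega\sum_{i\le\Delta}q_{z,i}$. Then
$\Ex L_{j+1}=L_j-\theta\sum_zp_zq_z^T$. Since $G_j$ is Eulerian,
\[
L_je_z=\sum_{u\to z}w_{uz}(e_z-e_u)=p_z+p_z',\qquad
L_j^Te_z=\sum_{z\to v}w_{zv}(e_z-e_v)=q_z+q_z' ,
\]
where $p_z'$ and $q_z'$ collect the waiting arcs and the arcs in slots
above $\Delta$. Each of these two collections has weight at most
$6k\omega$. As $L_j^2=\sum_z(L_je_z)(L_j^Te_z)^T$,
\[
\Ex L_{j+1}-T_j=\theta\sum_z\big(p_zq_z'^T+p_z'q_z^T+p_z'q_z'^T\big).
\]
Let $A_z=\sum_{u\to z}w_{uz}(x_z-x_u)^2$ and
$B_z=\sum_{z\to v}w_{zv}(y_z-y_v)^2$. These sum over $z$ to $2\|x\|_j^2$
and $2\|y\|_j^2$. By Cauchy--Schwarz, $|x^Tp_z|\le\sqrt{\Delta\omega A_z}$
and $|x^Tp_z'|\le\sqrt{6k\omega A_z}$, and similarly for $q_z$ and $q_z'$.
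Therefore
\[
|x^T(\Ex L_{j+1}-T_j)y|
\le3\theta\omega\sqrt{6k\Delta}\sum_z\sqrt{A_zB_z}
\le3\sqrt{6k/\Delta}\,\|x\|_j\|y\|_j
\le\frac\eta2\|x\|_j\|y\|_j .
\]

\emph{The deviation.} Let $\alpha_{z,i}=\sqrt{\omega/2}\,S_j^{-1/2}p_{z,i}$
and $\beta_{z,i}=\sqrt{\omega/2}\,S_j^{-1/2}q_{z,i}$. By assumption their
squared lengths are at most $4/k$. Each active arc has one in-slot and one
out-slot, so
\begin{equation}
\label{eq:frame}
\sum_{z,i}\alpha_{z,i}\alpha_{z,i}^T\preceq I,\qquad
\sum_{z,i}\beta_{z,i}\beta_{z,i}^T\preceq I .
\end{equation}
By~\eqref{eq:step}, it remains to show that
$\sum_{z}\sum_{i\le\Delta}\alpha_{z,i}\beta_{z,\pi_z(i)}^T$ is within
$\eta/2$ of its mean. Reveal the values $\pi_z(i)$ one at a time, vertex by
vertex, and consider the conditional expectations of this sum.

Fix $z$ and omit it from the notation. Just before $\pi(i)$ is revealed,
$s=\Delta-i+1$ values are unused. Nothing changes if $s=1$, so let
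$s\ge2$. Let $\bar\beta$ be the mean of $\beta_h$ over the unused $h$, and
let $\bar\alpha$ be the mean of $\alpha_{i+1},\ldots,\alpha_\Delta$. The
conditional expectation of the terms $i,\ldots,\Delta$ changes from
$(\alpha_i+(s-1)\bar\alpha)\bar\beta^T$ to
$\alpha_i\beta_{\pi(i)}^T+\bar\alpha(s\bar\beta-\beta_{\pi(i)})^T$. The
martingale difference is thus
\[
X_i=(\alpha_i-\bar\alpha)(\beta_{\pi(i)}-\bar\beta)^T .
\]
It satisfies $\|X_i\|\le16/k$ and
\[
\Ex_iX_iX_i^T\preceq\frac8k\Big(\alpha_i\alpha_i^T+
\frac1{s-1}\sum_{h\le\Delta}\alpha_h\alpha_h^T\Big),\qquad
\Ex_iX_i^TX_i\preceq\frac{16}{ks}\sum_{h\le\Delta}\beta_h\beta_h^T .
\]
The harmonic number $H_\Delta$ is at most $\ell$, because~\eqref{eq:long}
gives $\Delta\le1.1^\ell$. Summing over $i$ and $z$ and
using~\eqref{eq:frame}, both variance sums have norm at most $16\ell/k$.
Fact~\ref{fact:freedman} with $t=\eta/2$ bounds the failure probability by
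$2n\exp(-\eta^2k/(256\ell))\le2ne^{-\ell}$.
\QED

The leverage assumption sustains itself from one level to the next. From
now on let
\[
\xi=8\ell\eta,\qquad\kappa=6\ell^2 .
\]

\begin{lemma}
\label{lem:chain}
With probability at least $1-2n\ell e^{-\ell}$, all $S_j$ are positive
definite on $\HH$,
\begin{equation}
\label{eq:error}
\big\|S_{j+1}^{-1/2}E_jS_{j+1}^{-1/2}\big\|\le\xi\qquad(0\le j<\ell),
\end{equation}
and $\theta_\ell S_\ell\succeq I/(4\ell)$.
\end{lemma}

\Proof
Define $\tau_0=2/k$ and $\tau_{j+1}=(\tau_j+2/g)/(1-4\ell\eta)$. Since
$4\ell^2\eta\le1/2$ and $g\ge\ell k$, we have $\tau_j\le8/k$ for all
$j\le\ell$. We show by induction that $S_j\succ0$ and that
$\omega_jR_j(u,v)\le\tau_j$ for all active arcs of $G_j$. This holds at
level $0$, where the active arcs are loops. Suppose it holds at level $j$,
and that the event of Lemma~\ref{lem:onelevel} occurs.

Write $L_j=S_j+K$ with $K$ skew-symmetric. Then
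$x^TL_j^2x=|S_jx|^2-|Kx|^2$, so $x^TT_jx\ge x^T(S_j-\theta_jS_j^2)x$.
Lemma~\ref{lem:structure} gives $S_j-\theta_jS_j^2\succeq S_j/(4\ell)$.
Consequently
\begin{equation}
\label{eq:sym}
S_{j+1}\succeq S_j-\theta_jS_j^2-\eta S_j
\succeq(1-4\ell\eta)(S_j-\theta_jS_j^2)\succeq\frac{S_j}{8\ell}.
\end{equation}
This proves $S_{j+1}\succ0$ and~\eqref{eq:error}. Moreover,
\[
(S_j-\theta_jS_j^2)^{-1}=S_j^{-1}+\theta_j(I-\theta_jS_j)^{-1}
\preceq S_j^{-1}+4\ell\theta_jI ,
\]
so $R_{j+1}(u,v)\le(R_j(u,v)+8\ell\theta_j)/(1-4\ell\eta)$.

An active arc $u\to v$ present after Step 2 spans at most two active arcs
of $G_j$. The triangle inequality gives $\omega_{j+1}R_j(u,v)\le\tau_j$.
Also $8\ell\theta_j\omega_{j+1}=2\ell/\Delta_j\le2/g$. Hence
$\omega_{j+1}R_{j+1}(u,v)\le\tau_{j+1}$. An arc created in Step 3 is one of
$k$ parallel copies, so it has
$\omega_{j+1}R_{j+1}(u,v)\le2/k\le\tau_{j+1}$. This completes the
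induction.

Finally, let $\mu_j$ be the least eigenvalue of $\theta_jS_j$ on $\HH$, and
let $a=\min(\mu_j,1/(4\ell))$. All eigenvalues of $\theta_jS_j$ on $\HH$
lie in $[a,1-a]$, so~\eqref{eq:sym} gives
$\mu_{j+1}\ge1.9(1-4\ell\eta)\,a(1-a)\ge1.1a$. Since
$\mu_0\ge\theta_0/(2n^2)$, inequality~\eqref{eq:long} yields
$\mu_\ell\ge1/(4\ell)$.
\QED

We assume the conclusions of Lemma~\ref{lem:chain} from here on. They bound
each error $E_j$ in the norm of its own level, and norms of distant levels
can be far apart. On a directed cycle, for example, squaring keeps
increasing the energy of a slowly varying vector. The next lemma says that
the inverse at one level is nevertheless bounded between the norms of any
two later levels.

\begin{lemma}
\label{lem:key}
If $i\le a,a'\le\ell$, then $\|S_a^{1/2}L_i^{-1}S_{a'}^{1/2}\|\le\kappa$.
\end{lemma}

\Proof
Let $c_i$ be the maximum of the left side over $a,a'\ge i$.
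Fact~\ref{fact:basic} gives $c_\ell\le1$. We prove
$c_i\le c_{i+1}+5\ell$ by downward induction, which keeps every $c_i$ at
most $1+5\ell^2\le\kappa$.

Let $t$ be the maximum of $\|S_a^{1/2}T_i^{-1}S_{a'}^{1/2}\|$ over
$a,a'>i$. The identity
\[
T_i^{-1}=L_{i+1}^{-1}+L_{i+1}^{-1}E_iT_i^{-1}
\]
and~\eqref{eq:error} give $t\le c_{i+1}+c_{i+1}\xi t$. Since
$2\xi\kappa^2\le1$, it follows that $t\le c_{i+1}+1$.
By~\eqref{eq:additive}, $L_i^{-1}=T_i^{-1}-\theta_iP_i^{-1}$. For $a\ge i$
we have $\|S_a\|\le1/\theta_a\le1/\theta_i$, and $\|P_i^{-1}\|\le4\ell$.
Therefore
\[
\|S_a^{1/2}L_i^{-1}S_{a'}^{1/2}\|\le c_{i+1}+5\ell\qquad(a,a'>i).
\]
It remains to allow the index $i$ itself. For $a>i$ and a unit vector $u$,
part 3 of Fact~\ref{fact:basic} gives
\[
|S_i^{1/2}L_i^{-1}S_a^{1/2}u|^2=|S_i^{1/2}L_i^{-T}S_a^{1/2}u|^2
=u^TS_a^{1/2}L_i^{-1}S_a^{1/2}u\le c_{i+1}+5\ell .
\]
The right side is at least $1$, so this settles the cases where exactly
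one index equals $i$. If both do, the same fact bounds the norm by $1$.
\QED

Define the seminorms $\tn{x}_j=\max_{j\le a\le\ell}\|x\|_a$.
Lemma~\ref{lem:key} and~\eqref{eq:error} say that
\begin{equation}
\label{eq:tools}
\tn{L_j^{-1}y}_j\le\kappa\|y\|_a^*\quad(a\ge j),\qquad
\|E_jy\|_{j+1}^*\le\xi\|y\|_{j+1}.
\end{equation}
The preconditioner $Z$ unrolls~\eqref{eq:identity} along the chain. On
input $b_0$ it computes
\begin{equation}
\label{eq:cycle}
b_{j+1}=P_jb_j,\qquad y_\ell=0,\qquad y_j=\theta_jb_j+P_jy_{j+1},
\end{equation}
and returns $Zb_0=y_0$.

\begin{lemma}
\label{lem:contract}
Every $x$ satisfies $\tn{x-ZLx}_0\le\frac{\gamma}{2\kappa}\tn{x}_0$.
\end{lemma}

\Proof
We may assume that $x\in\HH$ and $\tn{x}_0=1$. Run~\eqref{eq:cycle} on
$b_0=Lx$, and let $x_j=L_j^{-1}b_j$ be the exact solution at level $j$.
From $L_{j+1}x_{j+1}=P_jL_jx_j=(L_{j+1}-E_j)x_j$ we get
$x_{j+1}=x_j-L_{j+1}^{-1}E_jx_j$. As $\kappa\ell\xi\le1/2$, the
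bounds~\eqref{eq:tools} give
\[
\tn{x_j}_j\le(1+\kappa\xi)^j\le2 .
\]
At the last level $\theta_\ell S_\ell\succeq I/(4\ell)$ and
$\|\theta_\ell L_\ell\|\le1$. Together with~\eqref{eq:long}, this implies
\begin{equation}
\label{eq:top}
\|b_\ell\|_\ell^*\le4\ell\|x_\ell\|_\ell\le8\ell,\qquad
\|b_\ell\|_0^*\le\sqrt{2n^2/\theta_\ell}\;\|b_\ell\|_\ell^*\le8\ell\eta .
\end{equation}
The residuals $\rho_j=b_j-L_jy_j$ satisfy $\rho_\ell=b_\ell$ and
$\rho_j=b_{j+1}-T_jy_{j+1}=\rho_{j+1}+E_jy_{j+1}$. Hence
\begin{equation}
\label{eq:residual}
x_j-y_j=L_j^{-1}\Big(b_\ell+\sum_{i=j}^{\ell-1}E_iy_{i+1}\Big).
\end{equation}
Let $Y=\max_j\tn{y_j}_j$. Apply~\eqref{eq:tools} to each term
of~\eqref{eq:residual}, using the first bound in~\eqref{eq:top}. This gives
$Y\le2+8\kappa\ell+\kappa\ell\xi Y$, and so $Y\le20\kappa\ell$. Now take
$j=0$ in~\eqref{eq:residual} and use the second bound in~\eqref{eq:top}:
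\[
\tn{x-y_0}_0\le8\kappa\ell\eta+20\kappa^2\ell^2\xi\le6000\,\ell^7\eta
\le\frac{\gamma}{2\kappa}.
\]
\QED

\section{Implementation and Parallelization}
\label{sec:implementation}

We first build and apply $Z$ under the assumptions of
Section~\ref{sec:analysis}, and then treat general degrees. Let $D$ be the
least perfect square that is at least $3\Delta_0$. Then $D\le4\Delta_0$, and
$D$ exceeds every slot count. We assign a processor to each vertex, slot
index in $[D]=\{1,\ldots,D\}$, and level.

\begin{lemma}
\label{lem:build}
With probability $1-e^{-\ell}$, the graphs $G_0,\ldots,G_\ell$ can be built
in $O(\ell)$ time and $O(nD\ell^2)$ work.
\end{lemma}

\Proof
All permutations are generated at once by sorting random keys of $O(\ell)$
bits. With the stated probability there are no ties, and conditioned on
this the permutations are uniform and independent.

The waiting weights and the slot counts do not depend on the permutations.
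Neither do the blocks of slots that Steps 3 and 4 append at each vertex.
The input has bounded degree, so one processor per vertex computes these
data in constant time per level. They are then broadcast to the slots, for
all levels in parallel.

We store a level as the injective map $\sigma_j$ that sends the out-slot of
each active arc to its in-slot. In Step 2 the copy $e'$ keeps the out-slot
of $e$, and $e''$ keeps its in-slot. If $\sigma_j(s)=(z,i)$ and
$i\le\Delta_j$, then
\[
\sigma_{j+1}(s)=\sigma_j(z,\pi_z(i)).
\]
If $i>\Delta_j$, the unused copy $e'$ receives the new in-slot
$d_z^-+i-\Delta_j$ of $z$. Unused copies $f''$ receive new out-slots in the
same way. All these maps are injective, so a level takes constant time with
exclusive reads and writes.
\QED

To apply $Z$ we use vectors indexed by $V\times[D]$. Let $x^\uparrow$ copy
$x(v)$ into all $D$ positions of $v$, and let $J$ be the projection that
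averages over the positions of each vertex. Define
\[
(M_jy)(u,i)=y(u,i)
-\theta_j\omega_jD\big(y(u,i)-y(\sigma_j(u,i))\big)
-\theta_j\sum_{u\to v\text{ waiting}}w_{uv}\big(y(u,i)-y(v,i)\big),
\]
omitting the middle term when out-slot $(u,i)$ is empty. Averaging over $i$
shows that $JM_jx^\uparrow=(P_jx)^\uparrow$. Since
$\theta_j\omega_jD\le2$, we have
$\|M_j\|\le1+4+6k\omega_j\theta_j\le6$.

We can apply $M_j$ in constant time. Reads are exclusive because
$\sigma_j$ is injective and the three waiting arcs into a vertex can take
turns. Only $J$ is slow. Fact~\ref{fact:expander}, used inside each vertex,
supplies a matrix $\Gamma$ that can be applied in constant time and
satisfies $J\Gamma=\Gamma J=J$ and $\|\Gamma-J\|\le1/4$.

\begin{lemma}
\label{lem:pipeline}
Let $v_0$ be given, and for $i\ge1$ let $v_i=J\sum_{h<i}M_{ih}v_h$, where
$\sum_h\|M_{ih}\|\le13$. Put $v_0(t)=v_0$ for all $t\ge0$. For $i\ge1$ put
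$v_i(0)=z_i(0)=0$ and
\[
z_i(t)=\sum_{h<i}M_{ih}v_h(t-1),\qquad
v_i(t)=\Gamma\big(v_i(t-1)+z_i(t)-z_i(t-1)\big).
\]
Then $|v_i(t)-v_i|\le65^i\,2^{-t}|v_0|$.
\end{lemma}

\Proof
Assume $|v_0|=1$ and use induction on $i$. Let $z_i=\sum_hM_{ih}v_h$ and
$a=26\cdot65^{i-1}$. The induction hypothesis gives
$|z_i(t)-z_i|\le a2^{-t}$ for $t\ge1$. The same holds for $t=0$, since
$|z_i|\le13^i$.

Because $J\Gamma=J$, the updates telescope to $Jv_i(t)=Jz_i(t)$. Hence
$|Jv_i(t)-v_i|\le a2^{-t}$. The remaining part $\phi(t)=|(I-J)v_i(t)|$
satisfies $\phi(0)=0$ and
\[
\phi(t)\le\tfrac14\big(\phi(t-1)+3a2^{-t}\big),
\]
so $\phi(t)\le\frac32a2^{-t}$. The total error is at most
$\frac52a2^{-t}=65^i2^{-t}$.
\QED

\begin{corollary}
\label{cor:apply}
There is a linear operator $\widetilde Z$ that can be applied in $O(\ell)$
time and $O(nD\ell^2)$ work, and satisfies
$\tn{x-\widetilde ZLx}_0\le(\gamma/\kappa)\tn{x}_0$ for all $x$.
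\end{corollary}

\Proof
With $u_j=y_j/\theta_j$, the recursion~\eqref{eq:cycle} becomes
\[
b_{j+1}^\uparrow=JM_jb_j^\uparrow,\qquad
u_j^\uparrow=J\Big(b_j^\uparrow+
\frac{\theta_{j+1}}{\theta_j}M_ju_{j+1}^\uparrow\Big).
\]
This is an instance of Lemma~\ref{lem:pipeline} with $2\ell$ vectors after
$b_0^\uparrow$. Each vector is used by at most two others, so one time step
for all of them takes constant time and $O(nD\ell)$ work. Broadcast $b_0$,
run $t$ steps, and output $\theta_0$ times the current value of $u_0$ at
the first position of each vertex. The resulting operator satisfies
\[
\|\widetilde Z-Z\|\le\theta_0\sqrt D\,65^{2\ell}\,2^{-t}.
\]
We also have $\tn{y}_0\le\theta_0^{-1/2}|y|$ and
$|Lx|\le2n\theta_0^{-1}\|x\|_0$. The numbers $n$, $D$, $1/\theta_0$ and
$\kappa/\gamma$ are all $2^{O(\ell)}$. So a suitable $t=O(\ell)$ gives
$\tn{(\widetilde Z-Z)Lx}_0\le\frac\gamma{2\kappa}\tn{x}_0$, and
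Lemma~\ref{lem:contract} finishes the proof.
\QED

Now consider a general input to Theorem~\ref{thm:main}. Give each end of
each arc its own copy of the vertex, and list the copies of $v$ as
$v_1,v_2,\ldots$. Let $f_i$ be the net weight that enters $v_1,\ldots,v_i$
along the original arcs. Add an arc $v_i\to v_{i+1}$ of weight
$B+\max(f_i,0)$ and an arc $v_{i+1}\to v_i$ of weight $B+\max(-f_i,0)$,
where $B\ge1$ is chosen below. The new graph is Eulerian. It has $2m$
vertices, in-degrees and out-degrees at most $3$, and weights in
$[1,B+nU]$. Sorting and prefix sums construct it in $O(\log n)$ time.

Let $L'$ be its Laplacian and $S'$ the symmetric part of $L'$. Let $F$ be
the matrix with $Fe_v=e_{v_1}$.

\begin{lemma}
\label{lem:degree}
For a suitable $B=N^{O(1)}$, if $\tilde x$ is an $(\epsilon/8)$-solution of
$L'x'=Fb$, then $F^T\tilde x$ is an $\epsilon$-solution of $Lx=b$.
\end{lemma}

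\Proof
Let $Q$ copy the value at $v$ to all copies of $v$, so that $Q^TF=I$. Write
$L'=BK+L''$, where $K$ is the Laplacian of the undirected unit weight paths
on the copies. Then $KQ=0$ and $Q^TL''Q=L$. The matrix $L''$ is an Eulerian
Laplacian with $\|L''\|\le6nU$, and its symmetric part satisfies
$S''\preceq S'$.

Write any vector as $x'=Qy+h$ with $y=F^Tx'$. The vector $h$ vanishes at
the first vertex of each path, and a path has at most $2n$ vertices.
Therefore
\[
|h|\le2n\|x'\|_K\le2nB^{-1/2}\|x'\|_{S'} .
\]
For large enough $B$ it follows that
\begin{equation}
\label{eq:restrict}
\|F^Tx'\|_S=\|Qy\|_{S''}\le\|x'\|_{S'}+\sqrt{6nU}\,|h|\le2\|x'\|_{S'} .
\end{equation}
By duality, $\|Fb\|_{S'^+}\le2\|b\|_{S^+}$.

Now take $x'=L'^+Fb$, so that $\|x'\|_{S'}\le2\|b\|_{S^+}$ by
Fact~\ref{fact:basic}. Multiplying $L'x'=Fb$ by $Q^T$ gives
$b=Ly+Q^TL''h$. Using Fact~\ref{fact:basic} again,
\[
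\|y-L^+b\|_S\le\|Q^TL''h\|_{S^+}\le(nU)^{O(1)}B^{-1/2}\|b\|_{S^+}
\le\tfrac\epsilon2\|b\|_{S^+}
\]
for a suitable $B=N^{O(1)}$. Finally, \eqref{eq:restrict} applied to
$\tilde x-x'$ gives $\|F^T\tilde x-y\|_S\le\frac\epsilon2\|b\|_{S^+}$.
\QED

\Proofof{Theorem~\ref{thm:main}}
By Lemma~\ref{lem:degree} it suffices to find an $(\epsilon/8)$-solution
on a graph of the kind treated in Section~\ref{sec:analysis}, with $2m$
vertices and $W=N^{O(1)}$. We denote this system by $Lx=b$ again. We can
choose $N\le\bar N\le N^{O(1)}$, so $\ell=O(\log N)$. For large $C$,
Lemmas~\ref{lem:chain} and~\ref{lem:build} fail with total probability at
most $N^{-d}$.

Start from $x=0$ and repeat $x\gets x+\widetilde Z(b-Lx)$.
By~\eqref{eq:tools}, the initial error is
$\tn{L^+b}_0\le\kappa\|b\|_{S^+}$. By Corollary~\ref{cor:apply}, each round
multiplies it by at most $\gamma/\kappa$. After $r+3$ rounds,
\[
\|x-L^+b\|_S\le\tn{x-L^+b}_0\le\gamma^{r+3}\|b\|_{S^+}
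\le\tfrac\epsilon8\|b\|_{S^+}.
\]
The time is $O(r\ell)$. Since $D=O(\ell g)=O(\gamma^{-4}\ell^{39})$, the
work is $O(r\,m\,\gamma^{-4}\ell^{41})$.
\QED

\section{Conclusion / Remarks}
\label{sec:conclusion}

Eulerian Laplacian systems with polynomially bounded weights have parallel
time complexity $\Theta(\log n)$ on exclusive-write PRAMs, and this time is
attained with work close to linear. Three limitations remain.

First, the power of $\log n$ in the work is large. We did not try to
optimize it, and the algorithm as analyzed is not practical. Second, in
$O(\log n)$ time we obtain nearly linear work or inverse polynomial error,
but we do not obtain both together. On directed graphs, constant error
relative to $\|L^+b\|_S$ may also require our high accuracy setting. Time
$O(\log n+\log(1/\epsilon))$ with nearly linear work would close this gap.
Third, graphs that are not Eulerian cost an extra factor of $\log n$ for
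finding a scaling, and we do not know whether it is needed.

\begin{appendix}

\section{Extensions and the Lower Bound}
\label{sec:extensions}

A matrix $A$ is \emph{row-column diagonally dominant} if all the excesses
$r_i=A_{ii}-\sum_{j\ne i}|A_{ij}|$ and $c_i=A_{ii}-\sum_{j\ne i}|A_{ji}|$
are nonnegative. Gremban's doubling~\cite{Gre96} turns such a matrix into an
Eulerian Laplacian.

\begin{corollary}
\label{cor:rcdd}
Theorem~\ref{thm:main} holds, with $S=(A+A^T)/2$, for every row-column
diagonally dominant matrix $A$ with $m\ge n$ nonzero entries whose nonzero
off-diagonal magnitudes and nonzero excesses lie in $[1,U]$.
\end{corollary}

\Proof
Take two vertices $i^+,i^-$ for each index and one extra vertex $o$. A
negative entry $A_{ij}$ gives arcs $i^\pm\to j^\pm$, and a positive
off-diagonal entry gives arcs $i^\pm\to j^\mp$, all of weight $|A_{ij}|$.
Add arcs $i^\pm\to o$ of weight $r_i$ and $o\to i^\pm$ of weight $c_i$,
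omitting those of weight zero. The graph is Eulerian because
$\sum_ir_i=\sum_ic_i$.

The isometry $\Phi x=(x,-x,0)/\sqrt2$ satisfies $L\Phi=\Phi A$ and
$L^T\Phi=\Phi A^T$. So $A$ is an orthogonal direct summand of $L$, and
$\Phi^T$ maps an $\epsilon$-solution of $Ly=\Phi b$ to an
$\epsilon$-solution of $Ax=b$.
\QED

For general Markov chains we use a version of the scaling iteration of
Cohen et al.~\cite{CKPPSV16}.

\begin{corollary}
\label{cor:markov}
Fix $c,\delta>0$ and let $\alpha=n^{-c}$. Let $P$ be a nonnegative
$n\times n$ matrix with row sums at most $1-\alpha$ and with $m\ge n$
nonzero entries, each at least $\alpha$. With high probability,
$(I-P)^{-1}b$ and $(I-P^T)^{-1}b$ can be computed to Euclidean error
$n^{-c}|b|$ in $O(\log^2n)$ time and $O(mn^\delta)$ work.
\end{corollary}

\Proof
Let $\zeta=n^{-O(1)}$ be sufficiently small, and write
$M_h=I-P+\diag(h)$. We maintain vectors $h$ and $s$ such that, entrywise,
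\[
h\ge\zeta\mathbf1,\qquad \mathbf1^Th\le n^2,\qquad M_h^Ts\ge\zeta s,
\]
and the entries of $s$ lie in $[n^{-O(1)},n^{O(1)}]$. Initially
$h=n\mathbf1$ and $s=\mathbf1$. Under these conditions $\diag(s)M_h$ is
row-column diagonally dominant. All its excesses and nonzero off-diagonal
magnitudes lie in a polynomial range, and hence so do the eigenvalues of
its symmetric part. After rescaling, Corollary~\ref{cor:rcdd} solves
systems in $M_h$ and $M_h^T$ to any inverse polynomial Euclidean error, in
$O(\log n)$ time and $O(mn^{\delta/2})$ work.

In one round, find $s'$ with $0.9h\le M_h^Ts'\le1.1h$, and set
\[
h_i'=\zeta+h_i\max(0,\,1-0.9/s_i').
\]
The matrix $M_h^{-1}$ is nonnegative, so $s'\ge0$. Then
$(1+h_i)s_i'\ge0.9h_i$, which gives $s_i'\ge\zeta/3$. Summing the entries
of $M_h^Ts'$ gives $\sum_i(\alpha+h_i)s_i'\le1.1\sum_ih_i$, which bounds
$s'$ from above. Also $(h_i-h_i')s_i'\le0.9h_i-\zeta s_i'$, so
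$M_{h'}^Ts'\ge\zeta s'$. Finally $1-0.9/t\le t/3.6$ for all $t>0$, so
\[
\sum_ih_i'\le n\zeta+\frac1{3.6}\sum_ih_is_i'\le n\zeta+\frac13\sum_ih_i .
\]
Thus the conditions are preserved, and $\sum_ih_i\le2n\zeta$ after
$O(\log n)$ rounds. Both $M_h^{-1}$ and $(I-P)^{-1}$ have $\ell_\infty$
operator norm at most $1/\alpha$, so at this point they differ by at most
$2n\zeta/\alpha^2$ in that norm. One more solve in $M_h$ or $M_h^T$ gives
the answer.
\QED

The lower bound uses the fact that computing the OR of $n$ bits takes
$\Omega(\log n)$ time on a CREW PRAM, with any number of processors and
arbitrary local computation~\cite{CDR86}, even with randomization and
bounded error~\cite{DKR94}.

\begin{lemma}
\label{lem:lower}
A randomized CREW PRAM that finds a $\frac12$-solution with probability at
least $2/3$ on all Eulerian graphs with $O(n)$ arcs and weights $O(n^2)$
needs $\Omega(\log n)$ time.
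\end{lemma}

\Proof
Given bits $z_1,\ldots,z_n$, take an undirected path $v_1,\ldots,v_n$ with
weights $8n^2$, and join each $v_i$ to a new vertex $o$ with weight
$1+8nz_i$. This graph can be written down in constant time. Let
$b=e_{v_1}-e_o$ and $R=b^TL^+b$. If all bits are zero, then $R\ge1/n$.
Otherwise $R\le n/(8n^2)+1/(8n)=1/(4n)$.

A $\frac12$-solution $x$ satisfies $|b^Tx-R|\le R/2$ by Cauchy--Schwarz. So
$x(v_1)-x(o)$ is at least $1/(2n)$ in the first case and at most $3/(8n)$
in the second, and two entries of $x$ determine the OR.
\QED

\end{appendix}

\end{document}
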